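\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\Hrad}{\cH_{\mathrm{rad}}}
\newcommand{\Hqs}{\cH_{\mathrm{qs}}}
\newcommand{\Hbh}{\cH_{\mathrm{bh}}}
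\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Assumption}{Assumption}

\begin{document}
\begin{center}
{\Large\bf Asymptotic completeness for Maxwell's equations\\[4pt] with a dispersive negative material}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract:} We study the time dependent Maxwell's equations in $\R^3$ with a bounded Lipschitz inclusion whose permittivity and permeability follow lossless Drude--Lorentz laws, and so are negative in certain frequency bands. The time-harmonic theory suggests that the singularities of the interface capture energy through black-hole waves. We identify exactly the energy which is captured. First we show that for every Lipschitz inclusion, the spectrum of the generator is absolutely continuous outside an explicit finite set. Then we prove asymptotic completeness. Up to standing modes, every field of finite energy splits at large times into a free wave and a wave which concentrates on the interface. The latter is governed by the absolutely continuous part of the Neumann--Poincar\'e operator. This holds for every Lipschitz inclusion if the two contrasts are not critical at the same frequencies, in particular for all non-magnetic materials. It holds for all materials, negative index ones included, for conical tips and for polyhedra. As a consequence, at almost every frequency the defect of unitarity of the scattering matrix has rank equal to the number of black-hole waves.

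\section{Introduction}
Metals at optical frequencies and certain metamaterials have a permittivity $\eps$ or a permeability $\mu$ which is negative while the losses remain small. When such a material meets the vacuum along an interface with corners, edges or tips, the lossless time-harmonic problem is ill-posed in the energy space for a whole set of contrasts, called critical. The cause is the existence of oscillating singularities of infinite energy, which behave like $r^{i\eta}$ at a 2D corner and like $r^{-1/2+i\eta}$ at a 3D tip. Those which carry energy towards the singular point are known as black-hole waves, and well-posedness is restored by a radiation condition at that point. This was shown by Bonnet-Ben Dhia, Chesnel and Claeys \cite{BCC13} for a 2D scalar problem. Bonnet-Ben Dhia, Chesnel and Rihani treated Maxwell's equations at a conical tip, first for critical $\eps$ \cite{BCR22}, then for $\eps$ and $\mu$ both critical \cite{BCR23}.

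\medskip
These works concern a fixed frequency. However a negative material is necessarily dispersive, and a lossless dispersive material gives rise to a unitary evolution \cite{Tip,FS}. To say that a tip absorbs energy is therefore to make a claim about the long time behaviour of a conservative system. The treatment of frequency dependent coefficients is left as an open question at the end of \cite{BCR23}, where it is pointed out that the number of black-hole waves and their exponents vary with the frequency.

The closest results that we know are the following. Cassier, Hazard and Joly \cite{CHJ1,CHJ2} give a complete spectral theory for a plane interface. Hazard and Paolantoni \cite{HP} determine the essential spectrum of a scalar Drude model in a polygonal cavity. Essential spectra are also studied in \cite{FM} for dissipative Drude--Lorentz media and in \cite{CDS} for the volume integral operator. The time evolution near a 2D corner is explored numerically in \cite{CCS}. For the Neumann--Poincar\'e operator, which describes the quasi-static approximation, Perfekt \cite{Per21} proves that a 2D corner produces absolutely continuous spectrum, and the essential spectrum is known for circular tips, wedges and polyhedra \cite{HeP,Per19,dLP}. We are not aware of an asymptotic completeness result for a lossless dispersive inclusion with a singular interface.

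\medskip
The goal of this article is to provide one. We consider a bounded Lipschitz inclusion in free space, of arbitrary size, and we prove three results.
\begin{itemize}
\item The generator of the evolution has no singular continuous spectrum. Its only possible eigenvalues are $0$ and the zeros and poles of $\eps(\om)$, $\mu(\om)$. No further assumption is needed here.
\item Every field orthogonal to the eigenvectors is, for large times, the sum of a free electromagnetic wave and of a quasi-static wave which concentrates on the interface. The quasi-static waves which occur are exactly those built on the absolutely continuous subspace of the Neumann--Poincar\'e operator. Thus the local energy of all such fields decays if and only if this subspace is trivial. At a conical tip, the captured energy approaches the tip exponentially fast.
\item For almost every $\om$, the scattering matrix $S(\om)$ satisfies
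\[
\operatorname{rank}\big(1-S(\om)^*S(\om)\big)=m(\eps(\om))+m(\mu(\om)),
\]
where $m$ is the multiplicity of that absolutely continuous spectrum. For a conical tip, the right hand side is the number $N_\eps+N_\mu$ of black-hole waves of \cite{BCR23}.
\end{itemize}
The last two results hold for every Lipschitz inclusion away from the frequencies where both contrasts are critical. They hold at these frequencies too if the inclusion is a polyhedron or if its normal is in $H^{1/2}$, which allows conical tips.

\medskip
We never follow the singular exponents as the frequency varies. Instead we compare the full operator with the direct sum of the free and quasi-static operators. A count of derivatives just fails to show that their coupling is of trace class. The missing gain comes from a reflection across the Lipschitz interface which is isometric up to a square summable error. Reflections are a usual tool for sign-changing problems \cite{BCC12,Ng}. Ours is built on the change of variables of Dahlberg, Kenig and Stein \cite{Dah}, and the error estimate is of the type found by Dorronsoro \cite{Dor}. The abstract scattering theory that we use is due to Kato, Birman, Pearson and Yafaev \cite{Pea,Yaf}. The proof of absolute continuity follows an idea from the theories of Lax--Phillips \cite{LP} and Sz.-Nagy--Foias \cite{SzF}: incoming and outgoing waves together should generate the whole space.

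\medskip
The outline is as follows. Section \ref{Setting} presents the model. In Section \ref{SecScalar}, we construct the reflection and study the quasi-static operator. Section \ref{SecAC} deals with absolute continuity and Section \ref{SecComplete} with asymptotic completeness. In Section \ref{SecTip}, we return to the conical tips and cavities of \cite{BCR23}. After some concluding remarks, two auxiliary results are proved in the appendix. The main results are Theorems \ref{ThmAC}, \ref{ThmMain} and \ref{ThmRank}.

\section{Setting of the problem}\label{Setting}

\subsection{General notation}
Let $\Om_-\subset\R^3$ be a bounded open set whose boundary $\Sigma$ is locally a Lipschitz graph, with outward unit normal $\nu$. Set $\Om_+:=\R^3\setminus\overline{\Om_-}$. These sets need not be connected. We denote by $\chi$ the indicator function of $\Om_-$, by $d(x)$ the distance to $\Sigma$, and by $\cB$ an open ball centered at the origin which contains $\overline{\Om_-}$. When $\Om_-$ is a polyhedron (with flat faces), $r(x)$ and $\ell(x)$ are the distances to its edges and to its vertices.

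Functions on $\Om_-$ are extended by zero. We set $\Lambda:=(1-\Delta)^{1/2}$ and $\dot H^1:=\{u\in L^6(\R^3)\,|\,\nabla u\in L^2\}$. The spectral projectors of a self-adjoint operator $H$ are written $\one_I(H)$. The Schatten classes are denoted by $\Sch_p$, so that $\Sch_1$ is the trace class and $\Sch_2$ the Hilbert--Schmidt class. We will use two classical facts.
\begin{itemize}
\item[(F1)] The restriction $H^s(\R^3)\to H^{s'}(\cB)$ is in $\Sch_p$ if $p(s-s')>3$. In particular $\chi\Lambda^{-1}\in\Sch_4$ and $\chi\Lambda^{-4}\in\Sch_1$.
\item[(F2)] A linear map $L$ from a Hilbert space to $L^2$ such that $|Lf(x)|\le g(x)\|f\|$, with $g\in L^2$, is in $\Sch_2$.
\end{itemize}

\subsection{The dispersive Maxwell operator}
The coefficients are equal to $1$ in $\Om_+$. In $\Om_-$ they are given, for $\sigma=\eps,\mu$, by
\[
\sigma(\om)=1+\sum_j\frac{f_{\sigma,j}^2}{\om_{\sigma,j}^2-\om^2},\qquad f_{\sigma,j}>0,\quad \om_{\sigma,j}\ge0 .
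\]
The sum is finite and may be empty. A term with $\om_{\sigma,j}=0$ is a Drude term. Thus $\eps(\om)$ and $\mu(\om)$ are the two contrasts. By partial fractions,
\[
\om(\sigma(\om)-1)=b_\sigma^*(M_\sigma-\om)^{-1}b_\sigma,
\]
where $M_\sigma$ is a real diagonal matrix of size $n_\sigma$ with distinct entries (the poles of $\sigma$) and $b_\sigma$ is a column with nonzero entries. Introduce the space
\[
\cH:=L^2(\R^3)^3\times L^2(\R^3)^3\times (L^2(\Om_-)^3)^{n_\eps}\times (L^2(\Om_-)^3)^{n_\mu}.
\]
The evolution is $i\partial_tU=\bA U$, where for $U=(E,H,P,Q)$,
\[
\bA U:=\big(i\curl H+b_\eps^*P,\ -i\curl E+b_\mu^*Q,\ b_\eps\chi E+M_\eps P,\ b_\mu\chi H+M_\mu Q\big).
\]
This operator is self-adjoint on the domain where $\curl E,\curl H\in L^2$. The conserved quantity $\|U\|^2$ is the energy of the field and of the oscillators of the material. For a solution proportional to $e^{-i\om t}$, eliminating $P$ and $Q$ gives the usual system
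\begin{equation}\label{Harmonic}
\curl E=i\om\big(1+(\mu(\om)-1)\chi\big)H,\qquad \curl H=-i\om\big(1+(\eps(\om)-1)\chi\big)E .
\end{equation}
Let $\cZ$ be the finite set made of $0$ and of the zeros and poles of $\eps$ and $\mu$. Let $\cZ'$ be the union of $\cZ$ and of the finite set where $\eps(\om)=-1$ or $\mu(\om)=-1$.

Denote by $\Pi$ the orthogonal projector of $L^2(\R^3)^3$ onto $\cG:=\nabla\dot H^1$. It is the Fourier multiplier $\xi\xi^\top/|\xi|^2$, which is bounded in $L^p$ for $1<p<\infty$. Write $\cH=\Hrad\oplus\Hqs$ with
\[
\Hrad:=\{(E,H,0,0)\,|\,\div E=\div H=0\},\qquad \Hqs:=\{(E,H,P,Q)\,|\,E,H\in\cG\}.
\]
In this decomposition,
\[
\bA=\begin{pmatrix}\bM&V\\ V^*&\bB\end{pmatrix},\qquad\text{and we set}\qquad \bA_0:=\begin{pmatrix}\bM&0\\ 0&\bB\end{pmatrix}.
\]
Here $\bM$ is the restriction to divergence free fields of the free Maxwell operator $\bM_0(E,H):=(i\curl H,-i\curl E)$. It is absolutely continuous and $\bM^2=-\Delta$. The bounded operator $\bB=\bB_\eps\oplus\bB_\mu$ is the quasi-static operator. One has
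\[
\bB_\eps(E,P)=(\Pi b_\eps^*P,\ b_\eps\chi E+M_\eps P),\qquad V(E,H,P,Q)=\big((1-\Pi)b_\eps^*P,\ (1-\Pi)b_\mu^*Q\big),
\]
and $\bB_\mu$ acts in the same way on $(H,Q)$. Since $V^*$ only involves $\chi E$ and $\chi H$, (F1) gives
\begin{equation}\label{Vschatten}
V^*\Lambda^{-1}\in\Sch_4,\qquad V^*\Lambda^{-4}\in\Sch_1 .
\end{equation}
We denote by $\Hbh\subset\Hqs$ the absolutely continuous subspace of $\bB$. Its elements are our black-hole waves.

\subsection{Critical contrasts}
Define on $\cG$ the self-adjoint operator $T:=\Pi\chi$, which satisfies $0\le T\le1$. It is equal to $1$ on the gradients of functions which vanish in $\Om_+$, and to $0$ on the gradients of functions which vanish in $\Om_-$. The orthogonal complement of these two subspaces is
\[
\cW:=\{\nabla v\in\cG\,|\,\Delta v=0\text{ in }\Om_+\cup\Om_-\}.
\]
Writing $v$ as a single layer potential identifies $T|_{\cW}$ with $\frac12-K^*$, where $K^*$ is the Neumann--Poincar\'e operator in the energy space $H^{-1/2}(\Sigma)$ (see \cite{KPS,dLP}).

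The scalar operator $-\div((1+(\kappa-1)\chi)\nabla\cdot)$ of contrast $\kappa\ne1$ is represented on $\cG$ by
\[
1+(\kappa-1)T=(\kappa-1)(T-\tau(\kappa)),\qquad \tau(\kappa):=1/(1-\kappa).
\]
We say that $\kappa$ is \emph{critical} if this operator is not Fredholm, that is if $\tau(\kappa)$ is in the essential spectrum of $T$. We denote by $m(\kappa)\in\{0,1,\dots,\infty\}$ the multiplicity of the absolutely continuous spectrum of $T$ at $\tau(\kappa)$. It is defined for almost every $\kappa<0$. Positive contrasts are not critical, and for them we set $m=0$.

\begin{Assumption}\label{Ass}
At least one of the following conditions holds.\\
i) The set of frequencies where $\eps(\om)$ and $\mu(\om)$ are both critical has measure zero.\\
ii) The normal $\nu$ belongs to $H^{1/2}(\Sigma)$.\\
iii) $\Om_-$ is a polyhedron.
\end{Assumption}
Condition $i)$ holds for every Lipschitz inclusion when $\mu\equiv1$. Condition $ii)$ holds for the conical tips of \cite{BCR23}. Indeed there $|\nabla\nu|\le C/|x|$, so that $\nu\in W^{1,4/3}(\Sigma)\subset H^{1/2}(\Sigma)$.

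\section{Study of the scalar and quasi-static operators}\label{SecScalar}

\subsection{An almost isometric reflection}
We write $\adj A$ for the adjugate of a matrix $A$. If $A$ is an orthogonal reflection, then $A^\top+\adj A=0$.

\begin{lemma}\label{LemReflection}
Each point of $\Sigma$ has a neighbourhood $\cO\subset\cB$ with a smooth Lipschitz map $R:\cO\cap\Om_+\to\Om_-$ such that the following holds, where $\mathsf D:=(DR)^\top+\adj DR$.\\[2pt]
i) $|R(x)-x|\le Cd(x)$ and $C^{-1}d(x)\le d(R(x))\le Cd(x)$.\\[2pt]
ii) If $s\in[1/2;1]$ and $\nu\in H^{1-s}(\Sigma)$, then $\int_{\cO\cap\Om_+}|\mathsf D|^2d^{2s-3}\,dx<\infty$. For $s=1$, there is no condition on $\nu$.\\[2pt]
iii) If $\Om_-$ is a polyhedron, then $\mathsf D(x)=0$ when $r(x)\ge Cd(x)$.\\[2pt]
iv) Let $v\in H^1(\Om_-)$ be harmonic. Then $v\circ R$ and $(\nabla v)\circ R$ are bounded in $L^2(\cO\cap\Om_+)$ by $C\|v\|_{H^1(\Om_-)}$, and $v\circ R$ has the same trace as $v$. Moreover the field equal to $\nabla v$ in $\Om_-$ and to $(\adj DR)(\nabla v)\circ R$ in $\Om_+$ is divergence free in $\cO$.
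\end{lemma}
\begin{proof}
Near the point, $\Om_-=\{(y,x_3)\,|\,x_3<g(y)\}$ with $g$ Lipschitz. After multiplication by a cut-off function, we can assume that $g$ has compact support in $\R^2$, and that $\nabla g\in H^{1-s}(\R^2)$ if $\nu\in H^{1-s}(\Sigma)$. Let $\theta$ be a radial mollifier with compact support, $\theta_h:=h^{-2}\theta(\cdot/h)$ and $g_h:=\theta_h*g$. The functions $\partial_hg_h$ and $h\nabla_{y,h}\nabla_yg_h$ have the form $\psi_h*\nabla g$, with $\psi$ smooth, compactly supported and of mean zero. In particular they are bounded.

Fix $c>2\sup|\partial_hg_h|$. The maps $\Phi_\pm(y,h):=(y,g_h(y)\pm ch)$ are smooth bi-Lipschitz bijections from $\{h>0\}$ onto the two sides of the graph. The distance from $\Phi_\pm(y,h)$ to the graph is comparable to $h$. Define
\[
R(\Phi_+(y,h)):=\Phi_-\Big(y+\frac{2ch\,\nabla g_h(y)}{1+|\nabla g_h(y)|^2},\,h\Big),
\]
and take $\cO$ small. Then $DR$ is bounded and $i)$ holds. The map $R$ need not be injective.

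If $g$ is affine, then $g_h=g$ and $R$ is the orthogonal reflection across the graph. This gives $iii)$, because the definition of $R$ near $\Phi_+(y,h)$ only uses $g$ in a disc of radius $Ch$ around $y$. In general, set
\[
\beta(y,h):=\sup_{|y'-y|\le ch}\big(|\partial_hg_h(y')|+h|\nabla_{y,h}\nabla_yg_h(y')|\big).
\]
The chain rule writes $DR$ as a product of three bounded matrices. Each differs by $O(\beta)$ from the matrix obtained for the affine function of slope $\nabla g_h(y)$. Hence $|\mathsf D|\le C\beta$. By the Sobolev inequality on discs of radius $2ch$, the integral $\int\beta(y,h)^2dy$ is bounded by a finite sum of terms $C\|\psi_h*\nabla g\|^2_{L^2}$, with $\psi$ as above. Since $\hat\psi(0)=0$, the Plancherel theorem yields
\[
\int_0^\infty\|\psi_h*\nabla g\|_{L^2}^2\,h^{2s-3}\,dh\le C\int_{\R^2}|\xi|^{2-2s}\,|\widehat{\nabla g}(\xi)|^2\,d\xi .
\]
This proves $ii)$.

Let $B_x$ be the ball of center $R(x)$ and radius $d(R(x))/2$. For $w$ harmonic in $B_x$, we have
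\begin{equation}\label{MeanValue}
|w(R(x))|^2\le C\,d(x)^{-3}\int_{B_x}|w|^2 .
\end{equation}
A point $z$ belongs to $B_x$ only if $|x-z|\le Cd(z)$ and $d(x)$ is comparable to $d(z)$. Integrating \eqref{MeanValue} in $x$ gives the bounds in $iv)$.

Extend $R$ by the identity on $\cO\cap\overline{\Om_-}$. The extension is Lipschitz. For small $a>0$, the function $v_a:=v(\cdot-ae_3)$ is harmonic in a neighbourhood of its range. Therefore $v_a\circ R\in H^1(\cO)$, and $(\adj DR)(\nabla v_a)\circ R$ is divergence free in $\cO$ by the Piola identity. By \eqref{MeanValue} applied to $v_a-v$ and to its gradient, these two functions converge in $H^1$ and in $L^2$ respectively as $a\to0$. This ends the proof of $iv)$.
\end{proof}

\subsection{A Hilbert--Schmidt property}
Cover $\Sigma$ by finitely many such neighbourhoods $\cO_j$, with maps $R_j$ and matrices $\mathsf D_j$. Choose real functions $\zeta_j\in C_0^\infty(\cO_j)$ whose sum is $1$ near $\Sigma$.

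For $s\in[1/2;1]$ and $f\in H^s(\R^3)^3$, define $u_f\in\dot H^1$ by $\nabla u_f=\Pi\chi f$. This function is harmonic in $\Om_+$. The Sobolev embedding and the mean value property give, with $3/p=3/2-s$,
\begin{equation}\label{Pointwise}
\|\nabla u_f\|_{L^p}\le C\|f\|_{H^s},\qquad |\nabla u_f(x)|\le C\,d(x)^{s-3/2}\,\|f\|_{H^s}\quad\text{in }\Om_+ .
\end{equation}
Similarly, since $W^{1,3}_{\rm loc}\subset L^{12}_{\rm loc}$, we have $|u_f|\le Cd^{-1/4}\|f\|_{H^{1/2}}$ in $\Om_+\cap\cB$.

\begin{proposition}\label{PropHS}
There is a Hilbert--Schmidt operator $L:H^{1/2}(\R^3)^3\to\cW$ such that for all $f\in H^{1/2}(\R^3)^3$ and $\nabla v\in\cW$,
\begin{equation}\label{Identity}
(f,\chi(1-2T)\nabla v)=\sum_j\int_{\Om_+}\zeta_j\nabla u_f\cdot\mathsf D_j\,(\nabla\overline v)\circ R_j\,dx+(Lf,\nabla v).
\end{equation}
If $s\in[1/2;1]$ and $\nu\in H^{1-s}(\Sigma)$, then $\Lambda^{-s}\chi\one_\Theta(T)\in\Sch_2$ for every compact set $\Theta\subset(0;1)\setminus\{1/2\}$.
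\end{proposition}
\begin{proof}
Write $u=u_f$. The left hand side of \eqref{Identity} is $\int_{\Om_+}\nabla u\cdot\nabla\overline v-\int_{\Om_-}\nabla u\cdot\nabla\overline v$. The function $u$ is harmonic in $\Om_+$, and $\sum_j\zeta_j\,v\circ R_j$ has the same trace as $v$. Hence
\[
\int_{\Om_+}\nabla u\cdot\nabla\overline v=\sum_j\int_{\Om_+}\nabla u\cdot\nabla(\zeta_j\,\overline v\circ R_j).
\]
Since $v$ is harmonic in $\Om_-$, the last statement of Lemma \ref{LemReflection} gives
\[
-\int_{\Om_-}\nabla u\cdot\nabla\overline v=-\sum_j\int_{\Om_-}\nabla(\zeta_ju)\cdot\nabla\overline v=\sum_j\int_{\Om_+}\nabla(\zeta_ju)\cdot(\adj DR_j)(\nabla\overline v)\circ R_j .
\]
Adding these identities, we obtain \eqref{Identity} with
\[
(Lf,\nabla v)=\int_{\Om_+}(d\,\nabla u)\cdot\Big(d^{-1}\sum_j(\overline v\circ R_j)\nabla\zeta_j\Big)+\sum_j\int_{\Om_+}u\nabla\zeta_j\cdot(\adj DR_j)(\nabla\overline v)\circ R_j .
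\]
The maps $f\mapsto d\,\nabla u_f$ and $f\mapsto u_f$ are Hilbert--Schmidt from $H^{1/2}$ to $L^2(\Om_+\cap\cB)$ by (F2). The factors which involve $v$ are bounded in $L^2$ by $C\|\nabla v\|$. For the first one, this follows from the Hardy inequality, because $\sum_j(v\circ R_j)\nabla\zeta_j$ vanishes on $\Sigma$. Thus $L\in\Sch_2$.

By \eqref{Pointwise}, item $ii)$ of Lemma \ref{LemReflection} and (F2), the maps $f\mapsto\zeta_j\mathsf D_j^\top\nabla u_f$ are Hilbert--Schmidt from $H^s$ to $L^2(\Om_+)$. So \eqref{Identity} shows that $\Lambda^{-s}\chi(1-2T)$ is Hilbert--Schmidt on $\cW$. It remains to observe that the range of $\one_\Theta(T)$ is contained in $\cW$ and that $1-2T$ is invertible on it.
\end{proof}

\subsection{The quasi-static operator}
\begin{proposition}\label{PropB}
i) For almost every $\om$, the multiplicity of the absolutely continuous spectrum of $\bB$ at $\om$ is $m(\eps(\om))+m(\mu(\om))$.\\[2pt]
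ii) Let $I'\subset\R\setminus\cZ'$ be a compact interval and $\bP=\bP_\eps\oplus\bP_\mu:=\one_{I'}(\bB)$. Then $\Lambda^{-s}V\bP\in\Sch_2$ if $s\in[1/2;1]$ and $\nu\in H^{1-s}(\Sigma)$. If $\sigma(\om)$ is critical for no $\om\in I'$, then $\bP_\sigma$ has finite rank.\\[2pt]
iii) For $\Psi\in\Hbh$ and $a>0$, the energy of $e^{-it\bB}\Psi$ in $\{d>a\}$ tends to zero as $|t|\to\infty$.
\end{proposition}
\begin{proof}
Write the polar decomposition $\chi|_\cG=\mathcal U\sqrt T$, where $\mathcal U$ is unitary from $(\ker T)^\perp$ onto the closure of $\chi\cG$. The space $(\ker T)^\perp\times(\operatorname{Ran}\mathcal U)^{n_\sigma}$ reduces $\bB_\sigma$. On its orthogonal complement, $\bB_\sigma=0\oplus M_\sigma$ has its spectrum in $\cZ$. On the space itself, $\mathcal U$ identifies $\bB_\sigma$ with $B_\sigma(T)$, where
\[
B_\sigma(\tau):=\begin{pmatrix}0&\sqrt\tau\,b_\sigma^*\\ \sqrt\tau\,b_\sigma&M_\sigma\end{pmatrix}.
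\]
For $\tau>0$, the eigenvalues of this matrix are the $n_\sigma+1$ roots $\om_k(\tau)$ of
\[
\om+\tau\,b_\sigma^*(M_\sigma-\om)^{-1}b_\sigma=\om\big(1+\tau(\sigma(\om)-1)\big).
\]
This function of $\om$ has a positive derivative between its poles, so the roots are simple and analytic in $\tau$. A root either vanishes identically or satisfies $\tau=1/(1-\sigma(\om_k(\tau)))$. In the second case $\om_k'\ne0$. A given $\om\ne0$ is attained by at most one pair $(k,\tau)$, and this proves $i)$.

Let $\Theta_\sigma:=\tau(\sigma(I'))\cap[0;1]$, which is empty if $\sigma\equiv1$. This compact set avoids $0$, $1/2$ and $1$. The projector $\bP_\sigma$ is a bounded matrix function of $T$ supported in $\Theta_\sigma$. As $\mathcal U=\chi T^{-1/2}$ on the range of $\one_{\Theta_\sigma}(T)$, the components $P$ or $Q$ of $\bP_\sigma$ have the form $\chi\one_{\Theta_\sigma}(T)L'$ with $L'$ bounded. Proposition \ref{PropHS} gives the first part of $ii)$. For the second part, note that $\Theta_\sigma$ then avoids the essential spectrum of $T$.

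For an element of $\Hbh$, the fields $E$, $H$ are in $\cW$ and the fields $P$, $Q$ are harmonic in $\Om_-$. By interior estimates, and because $|\nabla v(x)|\le C|x|^{-2}\|\nabla v\|$ at infinity for $\nabla v\in\cW$, the restriction to $\{d>a\}$ is compact on $\Hbh$. Since $e^{-it\bB}\Psi$ tends weakly to zero, we get $iii)$.
\end{proof}

\section{Absolute continuity of the spectrum}\label{SecAC}
If $F\in\Hrad$ has its Fourier transform in $C_0^\infty(\R^3\setminus\{0\})$, then $\|V^*e^{-it\bM}F\|$ decays rapidly as $|t|\to\infty$. By Cook's method, the isometries
\[
W_\pm^{\rm rad}:=\operatorname*{s-lim}_{t\to\pm\infty}e^{it\bA}e^{-it\bM}:\Hrad\to\cH
\]
exist. Their ranges reduce $\bA$ and are contained in its absolutely continuous subspace.

\begin{theorem}\label{ThmAC}
For every Lipschitz inclusion, the sum of the ranges of $W_+^{\rm rad}$ and $W_-^{\rm rad}$ is dense in $\one_{\R\setminus\cZ}(\bA)\cH$. In particular, $\bA$ has no singular continuous spectrum and no eigenvalue outside the finite set $\cZ$.
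\end{theorem}
\begin{proof}
The orthogonal complement of the two ranges reduces $\bA$. Let $U$ be an element of it with spectral support in a compact interval $I\subset\R\setminus\cZ$. We must show that $U=0$.

For a smooth function $\theta$, write $\theta(\bA)U=(E,H,P,Q)$ and set $\hat F(\theta):=(E,H)$, $\hat\jmath(\theta):=(b_\eps^*P,b_\mu^*Q)$. Then $\hat F$ and $\hat\jmath$ are distributions in the variable $\om$, supported in $I$, with values in $L^2(\R^3)^6$ and $L^2(\Om_-)^6$. They can be multiplied by smooth operator valued functions of $\om$. We have $(\bM_0-\om)\hat F=-\hat\jmath$, and $\hat F$ satisfies \eqref{Harmonic}.

\medskip\noindent
\textbf{Step 1.} We prove that $\hat F=0$ outside $\cB$. For $\delta>0$,
\begin{equation}\label{Abel}
\hat F+(\bM_0-\om\pm i\delta)^{-1}\hat\jmath=\pm i\delta(\bM_0-\om\pm i\delta)^{-1}\hat F .
\end{equation}
Applied to $\theta$, the right hand side is equal to
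\[
\delta\int_{\pm t>0}e^{-\delta|t|}e^{it\bM_0}F_\theta(t)\,dt,
\]
where $F_\theta(t)$ is the part $(E,H)$ of $e^{-it\bA}\theta(\bA)U$. This tends weakly to zero with $\delta$. For the divergence free component, the reason is that $\theta(\bA)U$ is orthogonal to the range of $W^{\rm rad}_\pm$. For the gradient component, on which $\bM_0=0$, the reason is that $0\notin I$.

On the other hand, $(\bM_0-z)^{-1}=(\bM_0+z+z^{-1}\nabla\div)(-\Delta-z^2)^{-1}$. For $x\notin\cB$ and $y\in\overline{\Om_-}$, the kernel of this operator extends smoothly to $z\in\R\setminus\{0\}$ from each half plane. As functions of $x$, its entries are outgoing solutions of the Helmholtz equation for one half plane, and incoming solutions for the other.

Let $\delta\to0$ in \eqref{Abel}. Take a Cartesian component of $\hat F$, and let $c(\om,\rho)$ be its coefficient on a spherical harmonic of degree $l$ on a sphere $|x|=\rho$ outside $\cB$. The two signs give
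\[
c(\om,\rho)=a_1(\om)\,h_l^{(1)}(\om\rho)=a_2(\om)\,h_l^{(2)}(\om\rho),
\]
where $h_l^{(1)}$, $h_l^{(2)}$ are the spherical Hankel functions and $a_1$, $a_2$ are scalar distributions supported in $I$. Differentiate in $\rho$. The Wronskian of the two Hankel functions is smooth and does not vanish near $I$, so $a_1=a_2=0$.

\medskip\noindent
\textbf{Step 2.} Let $\cO$ be an open set such that $\hat F$ vanishes on one of the two, possibly empty, sets $\cO\cap\Om_\pm$. Then \eqref{Harmonic} holds in the whole of $\cO$ with $\chi$ replaced by the constant $0$ or $1$. As $\om\eps(\om)\mu(\om)\ne0$ on $I$, we get $-\Delta\hat F=q(\om)\hat F$ in $\cO$, with $q=\om^2$ or $q=\om^2\eps\mu$. Thus $\|\Delta^n\hat F(\theta)\|_{L^2(\cO)}\le C^{n+1}$ for all $n$. The series $\sum_ns^{2n}(-\Delta)^n\hat F(\theta)/(2n)!$ then defines a harmonic function of $(x,s)\in\cO\times\R$. Therefore $\hat F(\theta)$ is real analytic in $\cO$.

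In particular $\hat F(\theta)$ is analytic in $\Om_+$ and in $\Om_-$. Every point of $\Sigma$ has a connected neighbourhood $\cO$ such that both sets $\cO\cap\Om_\pm$ are connected. If $\hat F$ vanishes on a nonempty open subset of $\cO$, it vanishes on one of these two sets, and then on $\cO$ by the preceding paragraph. So the set of points near which $\hat F$ vanishes is open and closed in $\R^3$. By Step 1, $\hat F=0$. The equations for $P$ and $Q$ now show that they vanish too, since $I$ avoids the spectra of $M_\eps$ and $M_\mu$.
\end{proof}

\section{Asymptotic completeness}\label{SecComplete}

\subsection{Analysis of the coupling term}
The $\Hrad$ components of $(\bA\pm i)^{-1}$ and of $(\bA_0\pm i)^{-1}$ are bounded into $H^1$. By \eqref{Vschatten} and the resolvent identity,
\begin{equation}\label{Compact}
(\bA-i)^{-1}-(\bA_0-i)^{-1}\quad\text{is compact.}
\end{equation}
Let $I'\subset\R\setminus\cZ'$ be a compact interval and let $I$ be a compact interval in its interior. Denote by $X_{\rm r}$ and $X_{\rm q}$ the components of $\one_I(\bA)$ in $\Hrad$ and $\Hqs$. Set
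\[
\bP:=\one_{I'}(\bB),\qquad Y:=(1-\bP)X_{\rm q},\qquad \bL:=\one_{[-1;1]}(\bM),\qquad \bN:=\bM^{-1}(1-\bL).
\]
The operator $\bN$ is a Fourier multiplier of order $-1$. Finally, define
\[
\bK:=\bP V^*\bN V\bP .
\]
This operator describes the interaction between electric and magnetic quasi-static waves.

\begin{proposition}\label{PropCoupling}
For every Lipschitz inclusion, we have $Y\in\Sch_2$ and
\[
\one_I(\bA_0)(\bA-\bA_0)\one_I(\bA)+\one_I(\bB)\,\bK X_{\rm q}\in\Sch_1 .
\]
\end{proposition}
\begin{proof}
The block form of $\bA$ gives
\[
\bM X_{\rm r}+VX_{\rm q}=X_{\rm r}\bA,\qquad V^*X_{\rm r}+\bB X_{\rm q}=X_{\rm q}\bA .
\]
Here and below, $\bA$ only acts on the range of $\one_I(\bA)$, where it is bounded. The first equation yields $X_{\rm r}=\bL X_{\rm r}-\bN VX_{\rm q}+\bN X_{\rm r}\bA$. By iteration,
\begin{equation}\label{Expansion}
X_{\rm r}=\bL X_{\rm r}-\sum_{k=1}^4\bN^kVX_{\rm q}\bA^{k-1}+\bN^4X_{\rm r}\bA^4 .
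\end{equation}
With \eqref{Vschatten}, we deduce that $V^*X_{\rm r}\in\Sch_4$ and that
\begin{equation}\label{Expansion2}
V^*X_{\rm r}+\sum_{k=1}^4V^*\bN^kV(\bP X_{\rm q}+Y)\bA^{k-1}\in\Sch_1 .
\end{equation}
The second equation yields $\bB Y-Y\bA=-(1-\bP)V^*X_{\rm r}$. Take a circle which surrounds $I$ and meets $\R$ in the interior of $I'$. Then
\[
Y=\frac1{2\pi i}\oint(\bB-z)^{-1}(1-\bP)\,V^*X_{\rm r}\,(\bA-z)^{-1}\,dz ,
\]
where the two resolvents are bounded on the ranges of $1-\bP$ and $\one_I(\bA)$. Hence $Y$ belongs to every class $\Sch_p$ which contains $V^*X_{\rm r}$. In particular $Y\in\Sch_4$.

Proposition \ref{PropB} with $s=1$ gives $\Lambda^{-1}V\bP\in\Sch_2$. Since a product of two operators of $\Sch_4$ is in $\Sch_2$, \eqref{Expansion2} shows that $V^*X_{\rm r}\in\Sch_2$. Therefore $Y\in\Sch_2$.

Now multiply \eqref{Expansion2} on the left by $\bP$. The operators $\bP V^*\bN^kVY$ for $k\ge1$, and $\bP V^*\bN^kV\bP$ for $k\ge2$, are products of two Hilbert--Schmidt operators. Thus $\bP V^*X_{\rm r}+\bK X_{\rm q}\in\Sch_1$. To conclude, write
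\[
\one_I(\bA_0)(\bA-\bA_0)\one_I(\bA)=\one_I(\bM)VX_{\rm q}+\one_I(\bB)V^*X_{\rm r},
\]
and note that $\one_I(\bM)V\in\Sch_1$ by \eqref{Vschatten}.
\end{proof}

\subsection{The case of polyhedra}
The normal of a polyhedron is in $H^s(\Sigma)$ only for $s<1/2$, so Proposition \ref{PropB} does not show that $\bK$ is of trace class. We use a weaker notion from \cite[Chapter 5]{Yaf}. A bounded operator $G$ is \emph{weakly smooth} for a self-adjoint operator $H$ if
\[
\sup_{0<\delta<1}\delta\,\|G(H-\lambda-i\delta)^{-1}\|^2<\infty\qquad\text{for almost every }\lambda\in\R .
\]
Every $G\in\Sch_2$ is weakly smooth for every $H$. Indeed, $\pi^{-1}\delta\|G(H-\lambda-i\delta)^{-1}\|_{\Sch_2}^2$ is then the Poisson integral of a finite measure.

\begin{proposition}\label{PropPoly}
If $\Om_-$ is a polyhedron, then $\Lambda^{-1/2}V\bP X_{\rm q}$ is weakly smooth for $\bA$, and $\Lambda^{-1/2}V\one_I(\bB)$ is weakly smooth for $\bB$.
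\end{proposition}
\begin{proof}
We prove the first statement. The proof of the second one is the same, with $Y=0$ and $E_{\rm r}=0$ below.

Let $\lambda\in I$ and $z=\lambda+i\delta$ with $\delta>0$ small. Consider $\Psi$ in the range of $\one_I(\bA)$ with $\|\Psi\|\le\delta^{1/2}$, and set $U=(E,H,P,Q):=(\bA-z)^{-1}\Psi$. We write $O(1)$ for a quantity which is bounded, in $L^2$ if it is a field, uniformly in $\delta$ and $\Psi$. Finitely many Hilbert--Schmidt operators, independent of $\lambda$, will appear. We take $\lambda$ outside a null set, so that each of them maps $U$ to $O(1)$.

As $Y\in\Sch_2$, it suffices to show that $\Lambda^{-1/2}b_\eps^*P=O(1)$ and $\Lambda^{-1/2}b_\mu^*Q=O(1)$. By symmetry we consider the first bound, and we can assume that $\eps\not\equiv1$. We also discard the finitely many $\lambda$ such that $\eps(\lambda)=1$, or $\eps'(\lambda)=0$, or $\tau(\eps(\lambda))$ is excluded in Lemma \ref{LemWedge} for one of the edges. From now on $\tau:=\tau(\eps(z))$. Note that $|\Im m\,\tau|$ is comparable to $\delta$.

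\medskip\noindent
\textbf{Step 1.} We first control the lower order terms. Write $E=\nabla v+E_{\rm r}$ with $v\in\dot H^1$ and $\div E_{\rm r}=0$. By Proposition \ref{PropB} with $s=3/4$, we have $\Lambda^{-3/4}VX_{\rm q}\in\Sch_2$. Then \eqref{Expansion} and (F1) show that $X_{\rm r}$ is Hilbert--Schmidt into $H^{1/4}(\cB)$. So $E_{\rm r}$ is bounded in $H^{1/4}(\cB)$.

The third equation of $(\bA-z)U=\Psi$, and then the gradient part of the first one, give
\begin{equation}\label{ScalarEq}
b_\eps^*P=z(1-\eps(z))\chi E+F',\qquad (T-\tau)\nabla v=\Pi(F-\chi E_{\rm r}),
\end{equation}
with $\|F\|+\|F'\|\le C\delta^{1/2}$. In particular $(T-\tau)\nabla v=O(1)$. Set $\nabla v_0:=\one_{\Theta_\eps}(T)\nabla v\in\cW$, with $\Theta_\eps$ as in the proof of Proposition \ref{PropB}. Since $\tau$ stays away from $[0;1]\setminus\Theta_\eps$,
\begin{equation}\label{v0}
\nabla v_0=\nabla v+O(1),\qquad (1-2T)\nabla v_0=(1-2\tau)\nabla v+O(1).
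\end{equation}
Proposition \ref{PropHS} now gives $\Lambda^{-3/4}\chi\nabla v=O(1)$. As $\nabla v=\tau^{-1}\nabla\Delta^{-1}\div(\chi\nabla v)+O(1)$, the function $v$ is bounded in $H^{1/4}(\cB)$. Finally $H^{1/4}(\cB)\subset L^{12/5}(\cB)$ and $r^{-1/8}\in L^{12}(\cB)$, so that
\begin{equation}\label{Lower}
\|r^{-1/8}v\|_{L^2(\cB)}+\|r^{-1/8}E_{\rm r}\|_{L^2(\cB)}=O(1).
\end{equation}

\noindent
\textbf{Step 2.} We estimate $\nabla v$ near the edges. Consider an edge of length $l$, with abscissa $s\in(0;l)$, and let $\rho$ be the distance to its line. Define
\[
\zeta:=s^3(l-s)^3\,\theta\Big(\frac{\rho}{s(l-s)}\Big)\quad\text{for }0<s<l,\qquad \zeta:=0\quad\text{elsewhere}.
\]
Here $\theta$ is a cut-off function equal to $1$ near $0$, with support so small that $\operatorname{supp}\zeta\subset\cB$ and that $\Om_-$ coincides with a wedge on $\operatorname{supp}\zeta$. Then $\zeta\in W^{2,\infty}(\R^3)$ and $\nabla\zeta$ is tangent to the two faces. Consequently,
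\[
\div((\chi-\tau)\nabla(\zeta v))=\zeta\div(F-\chi E_{\rm r})+2\div((\chi-\tau)v\nabla\zeta)-(\chi-\tau)v\Delta\zeta .
\]
Apply Lemma \ref{LemWedge} to $\phi=\zeta v$. We put in $F_2$ the terms which contain $F$, and in $F_1$ those which contain $v$ or $E_{\rm r}$. With \eqref{Lower}, this gives $r^{1/8}\zeta\nabla v=O(1)$.

Introduce the region $\cN_a:=\{x\in\cB\,|\,r(x)<a\,\ell(x)^{24}\}$. For $a$ small, each of its points satisfies $\zeta\ge c\,\ell^3\ge c'r^{1/8}$, where $\zeta$ is the function attached to the nearest edge. Hence
\begin{equation}\label{NearEdge}
\|r^{1/4}\nabla v_0\|_{L^2(\cN_a)}=O(1).
\end{equation}

\noindent
\textbf{Step 3.} On the ball $B_x$ of \eqref{MeanValue}, the functions $r$ and $\ell$ are comparable to $r(x)$ and $\ell(x)$. So we can fix $a'>0$ such that $B_x\subset\cN_a$ when $x\in\cN_{a'}$. Apply \eqref{Identity} to $v_0$ and to $f$ with $\|f\|_{H^{1/2}}\le1$, and split the integrals between $\cN_{a'}$ and its complement.

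We have $|\mathsf D_j|\,d^{-1}\le Cr^{-1}$ by item $iii)$ of Lemma \ref{LemReflection}. Moreover $r^{-2}$ is integrable on $\cB\setminus\cN_{a'}$, because $|\ln\ell|$ is integrable along the edges. By \eqref{Pointwise} and (F2), the integrals over the complement of $\cN_{a'}$ define a Hilbert--Schmidt form in $(f,\nabla v_0)$. They are therefore $O(1)$, and so is $(Lf,\nabla v_0)$. By \eqref{MeanValue}, the integrals over $\cN_{a'}$ are bounded by
\[
C\,\|r^{-1/4}\|_{L^6(\cB)}\,\|\nabla u_f\|_{L^3}\,\|r^{1/4}\nabla v_0\|_{L^2(\cN_a)},
\]
which is $O(1)$ by \eqref{Pointwise} and \eqref{NearEdge}. Thus $\Lambda^{-1/2}\chi(1-2T)\nabla v_0=O(1)$. Since $\tau$ stays away from $1/2$, \eqref{v0} and \eqref{ScalarEq} give $\Lambda^{-1/2}b_\eps^*P=O(1)$.
\end{proof}

\subsection{Main results}
\begin{theorem}\label{ThmMain}
Suppose that Assumption \ref{Ass} holds. Then the wave operators
\[
W_\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{it\bA}e^{-it\bA_0}
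\]
exist on $\Hrad\oplus\Hbh$ and are unitary from this space onto $\one_{\R\setminus\cZ}(\bA)\cH$. Thus for every $U\in\cH$, with $U_0:=\one_\cZ(\bA)U$, there are unique $F\in\Hrad$ and $\Psi\in\Hbh$ such that
\[
\lim_{t\to+\infty}\big\|e^{-it\bA}U-e^{-it\bA}U_0-e^{-it\bM}F-e^{-it\bB}\Psi\big\|=0 .
\]
Every pair $(F,\Psi)$ occurs, and $\|U\|^2=\|U_0\|^2+\|F\|^2+\|\Psi\|^2$.
\end{theorem}
\begin{proof}
We claim that almost every frequency is interior to a compact interval $I$ such that
\begin{equation}\label{Factor}
\one_I(\bA_0)(\bA-\bA_0)\one_I(\bA)=G_0^*G,
\end{equation}
with $G_0$ weakly smooth for $\bA_0$ and $G$ weakly smooth for $\bA$. Trace class operators have such a factorization. By taking direct sums, so has the sum of two operators which have one. In view of Proposition \ref{PropCoupling}, we only need to consider $\one_I(\bB)\bK X_{\rm q}$.

In case $i)$, almost every frequency has a neighbourhood $I'$ on which one of the contrasts is nowhere critical. Then $\bP_\eps$ or $\bP_\mu$ has finite rank. The operator $\bN$ is an odd function of $\bM$, so it exchanges the electric and magnetic components. Hence
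\[
\bK=\bP_\eps V^*\bN V\bP_\mu+\bP_\mu V^*\bN V\bP_\eps
\]
has finite rank. In the two other cases, write
\[
\one_I(\bB)\bK X_{\rm q}=\big(\Lambda^{-1/2}V\one_I(\bB)\big)^*\,(\Lambda\bN)\,\big(\Lambda^{-1/2}V\bP X_{\rm q}\big),
\]
where $\Lambda\bN$ is bounded. The outer factors are Hilbert--Schmidt in case $ii)$ by Proposition \ref{PropB}. They are weakly smooth in case $iii)$ by Proposition \ref{PropPoly}. This proves the claim.

By \eqref{Compact}, Lemma \ref{LemAbstract} applies to \eqref{Factor} and to its adjoint. So $e^{it\bA}e^{-it\bA_0}$ converges on a dense subset of the absolutely continuous subspace of $\bA_0$, hence on all of it. The same holds with $\bA$ and $\bA_0$ exchanged. The two limits are isometries between the absolutely continuous subspaces, and they are inverse to each other. These subspaces are $\Hrad\oplus\Hbh$ and, by Theorem \ref{ThmAC}, $\one_{\R\setminus\cZ}(\bA)\cH$.
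\end{proof}

\begin{remark}\label{RemLocal}
Suppose that $U_0=0$. By item $iii)$ of Proposition \ref{PropB}, the energy of $e^{-it\bA}U$ in any bounded neighbourhood of $\Sigma$ tends to $\|\Psi\|^2$. So for a material other than the vacuum, the local energy decays for all such $U$ if and only if the Neumann--Poincar\'e operator has no absolutely continuous spectrum. Its eigenvalues and its singular continuous spectrum retain no energy.
\end{remark}
\begin{remark}
The proof is local in frequency. Without Assumption \ref{Ass}, it gives existence and completeness for every Lipschitz inclusion on the open set of frequencies where at most one contrast is critical.
\end{remark}

The operator $S:=(W_+^{\rm rad})^*W_-^{\rm rad}$ maps the incoming free wave to the outgoing one. It commutes with $\bM$, so it is given by a family of contractions $S(\om)$, which is the scattering matrix. For a classical lossless scatterer, $S(\om)$ is unitary.

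\begin{theorem}\label{ThmRank}
Suppose that Assumption \ref{Ass} holds. For almost every $\om$,
\[
\operatorname{rank}\big(1-S(\om)^*S(\om)\big)=m(\eps(\om))+m(\mu(\om)).
\]
\end{theorem}
\begin{proof}
Let $\Gamma:\Hrad\to\Hbh$ be the second component of the isometry $W_+^*W_-^{\rm rad}$. Then $1-S^*S=\Gamma^*\Gamma$. The operator $\Gamma$ intertwines $\bM$ and $\bB$, so it is given by operators $\Gamma(\om)$ between the fibers of their spectral representations.

Suppose that $\Gamma^*\Psi=0$ with $\Psi\in\Hbh$. Then $W_+\Psi$ is orthogonal to the range of $W_-^{\rm rad}$. It is also orthogonal to the range of $W_+^{\rm rad}$, because $W_+$ is isometric. By Theorem \ref{ThmAC}, $\Psi=0$. Thus $\Gamma^*$ is injective, and so is $\Gamma(\om)^*$ for almost every $\om$. The rank of $\Gamma(\om)^*\Gamma(\om)$ is then the dimension of the fiber of $\Hbh$, which is given by Proposition \ref{PropB}.
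\end{proof}

\section{Conical tips and cavities}\label{SecTip}
In this section we use Pearson's theorem \cite{Pea}: if $H_0$, $H_1$ are self-adjoint, $J$ is bounded and $H_1J-JH_0\in\Sch_1$, then $e^{itH_1}Je^{-itH_0}$ converges strongly as $t\to\pm\infty$ on the absolutely continuous subspace of $H_0$.

\subsection{Black-hole waves at a conical tip}
Assume that $\Sigma$ is of class $C^\infty$ except at the origin, near which $\Om_-$ coincides with a cone $\mathcal K$ with smooth base. Consider the solutions $|x|^{-1/2+i\eta}\varphi(x/|x|)$, with $\eta\in\R$ and $\varphi\in H^1(\mathbb S^2)$, of the scalar equation of contrast $\kappa$ for this cone. Let $2N(\kappa)$ be the dimension of the space that they span. In the absence of Jordan chains, $N(\eps(\om))$ and $N(\mu(\om))$ are the numbers $N_\eps$ and $N_\mu$ of \cite{BCR23}.

\begin{proposition}
We have $m(\kappa)=N(\kappa)$ for almost every $\kappa<0$. Moreover, for all $\Psi\in\Hbh$ and $a>0$, there are $0<c_1<c_2$ such that for $t$ large, the energy of $e^{-it\bB}\Psi$ outside the shell $\{e^{-c_2t}<|x|<e^{-c_1t}\}$ is less than $a$.
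\end{proposition}
\begin{proof}
Define $T_c$ as $T$ with $\Om_-$ replaced by $\mathcal K$. Fix a compact interval $\Theta\subset(0;1)\setminus\{1/2\}$ and a real function $h\in C_0^\infty(\R)$ with $h'\neq0$ on $[0;1]$.

\medskip\noindent
\textbf{Step 1.} The Mellin transform decomposes $T_c$ into a direct integral of operators $T_c(\eta)$, $\eta\in\R$. They act on $H^1(\mathbb S^2)$ endowed with the quadratic form $\int|\nabla_S\varphi|^2+(\eta^2+1/4)|\varphi|^2$, and they represent the same integral taken over the base of the cone. For negative contrasts other than $-1$, the corresponding transmission problem is elliptic with parameter $\eta$ in the sense of \cite{AV}, since its symbol on the interface is $(1+\kappa)(\xi^2+\eta^2)^{1/2}$. Hence the spectrum of $T_c(\eta)$ near $\Theta$ is discrete, and it is empty for large $|\eta|$.

By analytic perturbation theory, this spectrum forms finitely many analytic arcs $\tau_j(\eta)$. The eigenfunctions are analytic in $\eta$ and smooth up to each side of the interface. No arc is constant, since a constant eigenvalue would persist for all $\eta$. For almost every $\kappa$ with $\tau(\kappa)\in\Theta$, there are $2N(\kappa)$ pairs $(j,\eta)$ such that $\tau_j(\eta)=\tau(\kappa)$, and all have $\tau_j'(\eta)\ne0$. As $T_c(-\eta)=T_c(\eta)$, the velocity $(h\circ\tau_j)'(\eta)$ is negative for exactly half of them.

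Consider a wave packet $\nabla u$ on one arc, with a smooth amplitude compactly supported where the velocity lies in $(v_1;v_2)$. Set $\nabla u_t:=e^{-ith(T_c)}\nabla u$. By non-stationary phase, the $L^2$ norms of $\nabla u_t$ and $u_t/|x|$ outside $\{v_1t<\ln|x|<v_2t\}$ tend to zero as $t\to+\infty$.

\medskip\noindent
\textbf{Step 2.} Let $\zeta$ be a cut-off function equal to $1$ near the origin and supported where $\Om_-$ is conical. Define $J\nabla u:=\nabla(\zeta u)$ on $\cG$. It differs from the multiplication by $\zeta$ by a compact operator, so $J-J^*$ is compact. If $\nabla u'=T_c\nabla u$, then
\[
(TJ-JT_c)\nabla u=\nabla\Delta^{-1}\Big(\nabla\zeta\cdot(\chi\nabla u-\nabla u')+\div\big((\chi u-u')\nabla\zeta\big)\Big).
\]
The same formula holds with $T$ and $T_c$ exchanged. It only involves $u$ and $u'$ on the support of $\nabla\zeta$.

Away from the tip, the potentials of the elements of the ranges of $\one_\Theta(T_c)$ and $\one_\Theta(T)$ are smooth up to each side of the interface, with local bounds on all derivatives. For $T_c$ this follows from Step 1. For $T$, it holds because their densities are in the range of every power of $K^*$, which is a pseudodifferential operator of order $-1$ on the smooth part of $\Sigma$. Therefore $(TJ-JT_c)\one_\Theta(T_c)$ and $(T_cJ-JT)\one_\Theta(T)$ are of trace class, and $(1-J)\one_\Theta(T)$ is compact. By Fourier inversion and Duhamel's formula, the trace class properties persist when $T$, $T_c$ are replaced by $h(T)$, $h(T_c)$ in the first factors.

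\medskip\noindent
\textbf{Step 3.} By Pearson's theorem, $e^{ith(T)}Je^{-ith(T_c)}$ and $e^{ith(T_c)}Je^{-ith(T)}$ converge as $t\to+\infty$ on the absolutely continuous subspaces associated with $\Theta$. The two limits are adjoint to each other. The second one is isometric because $(1-J)\one_\Theta(T)$ is compact. By Step 1, the first one is isometric on the packets with negative velocity and vanishes on those with positive velocity. So over $\Theta$, the absolutely continuous part of $T$ is unitarily equivalent to the part of $T_c$ with negative velocity. This gives $m=N$.

It also shows that for $w$ in this absolutely continuous subspace of $T$, the field $e^{-ith(T)}w$ is asymptotic to a wave of the cone with negative velocities. By Step 1 and density, it has the stated localization. Finally, by the proof of Proposition \ref{PropB}, for a dense set of $\Psi\in\Hbh$ each component of $e^{-it\bB}\Psi$ is a finite sum of such fields, possibly multiplied by $\chi$, with $h=\om_k$ on $\Theta$.
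\end{proof}

\subsection{Perfectly conducting cavities}
Let $\Om$ be a bounded Lipschitz domain which contains $\overline{\Om_-}$, where $\Om_-$ is again a general inclusion. Define the self-adjoint operator $\bA_\Om$ as $\bA$, for fields $E$, $H$ on $\Om$ with $E\times\nu=0$ on $\partial\Om$.

\begin{proposition}
Suppose that Assumption \ref{Ass} holds. For every $U$ in the absolutely continuous subspace of $\bA_\Om$, there is a unique $\Psi\in\Hbh$ such that $\|e^{-it\bA_\Om}U-e^{-it\bB}\Psi\|\to0$ as $t\to+\infty$, the fields being extended by zero. The map $U\mapsto\Psi$ is unitary. In particular, the absolutely continuous spectrum of $\bA_\Om$ has multiplicity $m(\eps(\om))+m(\mu(\om))$.
\end{proposition}
\begin{proof}
Let $J$ be the multiplication by a real function $\zeta\in C_0^\infty(\Om)$ equal to $1$ near $\overline{\Om_-}$. Then $\bA_\Om J-J\bA$ is the multiplication by a smooth matrix compactly supported in $\Om_+\cap\Om$. Let $I\not\ni0$ be a compact interval. The fields in the ranges of $\one_I(\bA)$ and $\one_I(\bA_\Om)$ satisfy $\|\Delta^n(E,H)\|_{L^2(\Om_+\cap\Om)}\le C^n\|U\|$. By interior regularity and (F1), Pearson's theorem applies to $J\one_I(\bA)$ and to $J^*\one_I(\bA_\Om)$. Hence $e^{it\bA_\Om}Je^{-it\bA}$ and $e^{it\bA}J^*e^{-it\bA_\Om}$ converge on the absolutely continuous subspaces, to limits which are adjoint to each other.

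By Weber's compactness theorem \cite{Web}, $(1-\zeta)\one_I(\bA_\Om)$ is compact. So the second limit is isometric. The first limit vanishes on $W_+\Hrad$, and it is isometric on $W_+\Hbh$ by item $iii)$ of Proposition \ref{PropB}. By Theorem \ref{ThmMain}, the second limit is therefore unitary onto $W_+\Hbh$, which gives the result.
\end{proof}

\section{Concluding remarks}
We have described the long time behaviour of all finite energy fields in the presence of a lossless dispersive inclusion satisfying Assumption \ref{Ass}. The Neumann--Poincar\'e operator is usually introduced as an approximation for small particles. Theorem \ref{ThmMain} shows that whatever the size of the inclusion, its absolutely continuous part gives the exact asymptotic dynamics of the energy captured by the interface. Theorem \ref{ThmRank} shows that the multiplicity of this part can be read from the far field.

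One case remains outside our analysis: the frequencies where both contrasts are critical, for an inclusion which is not a polyhedron and whose normal is not in $H^{1/2}$. Curved edges are an example. There Theorem \ref{ThmAC} and Proposition \ref{PropCoupling} still apply, but for a general Lipschitz interface we only know that $\bK$ is Hilbert--Schmidt, and we do not know whether completeness holds. Besides, our method gives no rate of convergence in time, and Theorem \ref{ThmRank} gives no information at one prescribed frequency.

\section{Appendix}

\subsection{Weakly smooth perturbations}
The next lemma is a local form of the stationary scheme of Birman and Yafaev \cite[Chapter 5]{Yaf}. We include a proof of the version that we need. All Hilbert spaces are separable.

\begin{lemma}\label{LemAbstract}
Let $H_0$, $H_1$ be self-adjoint operators whose difference is bounded and whose resolvents differ by a compact operator. Let $I$ be a compact interval. Assume that $\one_I(H_1)(H_1-H_0)\one_I(H_0)=G_1^*G_0$, with $G_j$ weakly smooth for $H_j$. Then for every $f$ in the absolutely continuous subspace of $H_0$ with spectral support in $I$, the vector $e^{itH_1}e^{-itH_0}f$ converges as $t\to\pm\infty$ to an element of the absolutely continuous subspace of $H_1$.
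\end{lemma}
\begin{proof}
Changing $H_j$ into $-H_j$ if necessary, we consider $t\to+\infty$. Set $z=\lambda+i\delta$, $R_j:=(H_j-z)^{-1}$ and $J:=\one_I(H_1)\one_I(H_0)$, so that $H_1J-JH_0=G_1^*G_0$. Let $\cF_j$ be the spectral representation of the absolutely continuous part of $H_j$, extended by zero. By Fatou's theorem, for each vector $w$,
\begin{equation}\label{Fatou}
\lim_{\delta\to0^+}\frac\delta\pi\|R_jw\|^2=\|(\cF_jw)(\lambda)\|^2\quad\text{for almost every }\lambda .
\end{equation}
Apply this to $w=G_j^*y$ for $y$ in a countable dense set. Since $\|R_jG_j^*\|=\|G_jR_j\|$, there are bounded operators $Z_j(\lambda)$ such that $(\cF_jG_j^*y)(\lambda)=Z_j(\lambda)y$.

By density, we can assume that $\cF_0f$ is supported in a compact subset of the interior of $I$ on which $\|Z_0\|$ is bounded. Then $g(t):=G_0e^{-itH_0}f$ is the Fourier transform of $Z_0^*\cF_0f$, so it is square integrable. Moreover $f=\phi(H_0)f$ for a continuous $\phi$ supported in $I$, and $\phi(H_0)-\phi(H_1)$ is compact. Hence
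\begin{equation}\label{JtoOne}
(1-J)e^{-itH_0}f\to0 .
\end{equation}
It suffices therefore to study
\[
w(t):=e^{itH_1}Je^{-itH_0}f=Jf+i\int_0^te^{isH_1}G_1^*g(s)\,ds .
\]
The function $\gamma(z):=G_0R_0f=i\int_0^\infty e^{isz}g(s)\,ds$ is in the Hardy class $H^2$, so it has a strong boundary value $\gamma(\lambda)$ almost everywhere. By the Plancherel theorem, $\cF_1w(t)$ converges in $L^2$, on every set where $\|Z_1\|$ is bounded, to
\[
w_\infty(\lambda):=(\cF_1Jf)(\lambda)+Z_1(\lambda)\gamma(\lambda).
\]
As $\|w(t)\|\le\|f\|$, we deduce that $\cF_1w(t)$ converges weakly to $w_\infty$.

Now $JR_0f=R_1(Jf+G_1^*\gamma(z))$. Apply \eqref{Fatou} to $Jf+G_1^*y$ for $y$ in a countable dense set, and use the weak smoothness of $G_1$ to replace $y$ by $\gamma(z)$. We find that $\pi^{-1}\delta\|JR_0f\|^2\to\|w_\infty(\lambda)\|^2$ almost everywhere. On the other hand, by \eqref{JtoOne},
\[
\frac\delta\pi\int_\R\|(1-J)R_0f\|^2\,d\lambda=2\delta\int_0^\infty e^{-2\delta t}\|(1-J)e^{-itH_0}f\|^2\,dt\longrightarrow0 .
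\]
Passing to a subsequence and using \eqref{Fatou} for $j=0$, we get $\|w_\infty(\lambda)\|=\|(\cF_0f)(\lambda)\|$ almost everywhere. Thus $\|w_\infty\|=\|f\|\ge\|w(t)\|$, and $w(t)$ converges in norm to $\cF_1^*w_\infty$.
\end{proof}

\subsection{The infinite wedge}
Use cylindrical coordinates $(\rho,\vartheta,s)$. Let $\chi_\alpha$ be the indicator function of the wedge $\{0<\vartheta<\alpha\}$, with $\alpha\in(0;2\pi)\setminus\{\pi\}$. Set $\cD\phi:=(\nabla\phi,\phi)$ and $w:=\min(\rho,1)^{1/8}$. The separation of variables used below goes back to \cite{DM}.

\begin{lemma}\label{LemWedge}
Let $\tau_0\in\R\setminus\{0,1/2,1,\alpha/2\pi,1-\alpha/2\pi\}$. There is $C>0$ such that for all non-real $\tau$ close to $\tau_0$, the following holds. If $\phi\in H^1(\R^3)$ satisfies
\[
\int_{\R^3}(\chi_\alpha-\tau)\,\cD\phi\cdot\overline{\cD\psi}\,dx=\int_{\R^3}(F_1+F_2)\cdot\overline{\cD\psi}\,dx\qquad\forall\psi\in H^1(\R^3),
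\]
then $\|w\,\cD\phi\|\le C\big(\|w^{-1}F_1\|+|\Im m\,\tau|^{-1/2}\|F_2\|\big)$.
\end{lemma}
\begin{proof}
Let $\Pi_1$ be the orthogonal projector of $L^2(\R^3)^4$ onto $\cD H^1(\R^3)$, and let $T_1:=\Pi_1\chi_\alpha$ on that space. The equation reads $(T_1-\tau)\cD\phi=\Pi_1(F_1+F_2)$. It is enough to prove that
\begin{equation}\label{WedgeLAP}
\|w(T_1-\tau)^{-1}\Pi_1w\|\le C,
\end{equation}
since the resolvent identity then gives $\|w(T_1-\tau)^{-1}\|^2\le C/|\Im m\,\tau|$.

Take the Fourier transform in $s$, with dual variable $\xi$, and dilate $\rho$ by $(1+\xi^2)^{1/2}$. Each fiber of $T_1$ becomes the operator defined in the same way in $\R^2$, and the weight becomes at most $w$. So we can work in $\R^2$.

The Kontorovich--Lebedev transform diagonalizes $-(\rho\partial_\rho)^2+\rho^2$ in $L^2(d\rho/\rho)$. The generalized eigenfunctions are the Bessel functions $K_{i\eta}(\rho)$, with eigenvalues $\eta^2$, $\eta>0$. This transform decomposes $T_1$ into operators on $H^1(\mathbb S^1)$, endowed with the quadratic form $\int|\varphi'|^2+\eta^2|\varphi|^2$, which represent the same integral over $(0;\alpha)$. Apart from $0$ and $1$, their spectrum consists of the two simple eigenvalues
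\[
\tau_\pm(\eta)=\frac12\pm\frac{\sinh((\pi-\alpha)\eta)}{2\sinh(\pi\eta)} .
\]
The eigenfunctions $\varphi_{\pm,\eta}$ are odd or even with respect to the bisector and depend smoothly on $\eta$. We have $\tau_\pm'(\eta)\neq0$ for $\eta>0$, and the limits of $\tau_\pm$ at $0$ and at infinity are among the excluded values. Hence, up to a uniformly bounded operator,
\[
(T_1-\tau)^{-1}\Pi_1=\sum_\pm\int_0^\infty\frac{\theta_\pm(\eta)\,(\,\cdot\,,e_{\pm,\eta})\,e_{\pm,\eta}}{\tau_\pm(\eta)-\tau}\,d\eta,\qquad e_{\pm,\eta}:=\cD(K_{i\eta}\varphi_{\pm,\eta}),
\]
with $\theta_\pm\in C_0^\infty(0;\infty)$. The functions $e_{\pm,\eta}$ and $\partial_\eta e_{\pm,\eta}$ decay exponentially at infinity and are $O(\rho^{-1}|\ln\rho|)$ at the origin. So $\eta\mapsto w\,e_{\pm,\eta}$ is of class $C^1$ with values in $L^2(\R^2)^3$. The Cauchy integral of a compactly supported $C^1$ function is bounded up to the real axis, and this proves \eqref{WedgeLAP}.
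\end{proof}

\end{document}
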